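\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm: A}}
\newtheorem*{thmB}{Theorem \ref{thm: B}}
\newtheorem*{corC}{Corollary \ref{cor: C}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\I{\mathcal{I}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vb}{vb}

\begin{document}

\begin{center}
{\LARGE\textsc{Finite index subgroups of mapping class groups: twisted cohomology and the Franchetta problem}}
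\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{center}
\begin{minipage}{0.78\textwidth}
\textsc{Abstract.} We compute $H^1(\Gamma;V)$ for every finite index subgroup $\Gamma$ of a mapping class group of genus $g\geqslant 3$ and every non-trivial irreducible algebraic representation $V$ of the symplectic group. The answer does not depend on $\Gamma$. It follows that the rational form of Franchetta's conjecture holds over every finite \'etale cover of the moduli space of curves. We also show that the virtual first Betti number of the Torelli group exceeds that of the mapping class group by exactly $\binom{2g}{3}-2g$.
\end{minipage}
\end{center}

\bigskip

\section{Introduction}

This paper is concerned with the cohomology that a mapping class group can acquire on passing to a subgroup of finite index. For the arithmetic group $\Sp_{2g}(\Z)$, with $g\geqslant 2$, nothing is acquired in degree one: every finite index subgroup has vanishing first cohomology with coefficients in every algebraic representation.

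Much less is understood for the mapping class group $\Mod_g$ of a closed surface of genus $g$. With trivial coefficients the problem is Ivanov's question~\cite{ivanov}, which asks whether a finite index subgroup can map onto $\Z$. We deal with all the other algebraic coefficient systems. These are the ones that govern families of algebraic cycles on curves and Jacobians, since a normal function over a finite cover of moduli space has a class in the first cohomology of the corresponding subgroup.

The earlier computations that we know of restrict the subgroup. They concern the Torelli group $\I_g$, which is the kernel of $\Mod_g\to\Sp_{2g}(\Z)$.
\begin{enumerate}
\item Johnson~\cite{johnson3} computed $H_1(\I_g;\Q)$ for $g\geqslant 3$. Hain~\cite{hain} deduced the twisted first cohomology of the finite index subgroups of $\Mod_g$ that contain $\I_g$, and classified the normal functions over the corresponding covers.
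\item Putman~\cite{putmanjohnson} showed that Johnson's answer persists for the finite index subgroups of $\I_g$ that contain the Johnson kernel.
\item Ershov and He~\cite{ershovhe} studied the abelianisations of subgroups that contain a term of the lower central series of $\I_g$.
\end{enumerate}
In all of these cases the subgroup meets $\I_g$ in the preimage of a subgroup of a nilpotent quotient. We remove every restriction on the subgroup. Let $\Mod_{g,n}$ be the pure mapping class group of genus $g$ with $n$ punctures, let $H$ be the rational first homology of the closed surface, and put $U=(\bigwedge^3H)/H$.

\begin{thmA}
Let $g\geqslant 3$ and $n\geqslant 0$, let $\Gamma\leqslant\Mod_{g,n}$ have finite index, and let $V$ be a non-trivial irreducible algebraic representation of $\Sp(H)$. Then restriction $H^1(\Mod_{g,n};V)\to H^1(\Gamma;V)$ is an isomorphism. Its target has dimension $n$ if $V\cong H$, dimension $1$ if $V\cong U$, and is zero otherwise.
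\end{thmA}

Franchetta's conjecture says that the Picard group of the generic curve is generated by the canonical class. It was proved by Arbarello and Cornalba~\cite{ac}, and Hain~\cite{hain} established a version for curves with abelian level structures. The case $V=H$ of the theorem gives the rational statement for arbitrary level structures.

\begin{corC}
Let $g\geqslant 3$, let $\Gamma\leqslant\Mod_{g,n}$ be torsion-free of finite index, and let $C$ be the generic curve over the corresponding cover of $\mathcal M_{g,n}$. Then the canonical class and the $n$ marked points form a basis of $\Pic(C)\otimes\Q$.
\end{corC}

The method applies to all finite index subgroups of the Torelli group, including those which are not cut out by finite index subgroups of $\Mod_g$. Write $\vb_1(G)$ for the supremum of the first Betti numbers of the finite index subgroups of $G$.

\begin{thmB}
Let $g\geqslant 3$ and let $\Lambda\leqslant\I_g$ be a finite index subgroup which is normal in $\Mod_g$. Then there is a finite index subgroup $\Gamma\leqslant\Mod_g$ containing $\Lambda$ such that $H_1(\Lambda;\Q)\cong U\oplus H_1(\Gamma;\Q)$ as $\Gamma$-modules. Moreover
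\[ \vb_1(\I_g)=\vb_1(\Mod_g)+\binom{2g}{3}-2g. \]
\end{thmB}

We should be clear about what is left open. Our argument says nothing about trivial coefficients, and so it does not answer Ivanov's question. It shows that trivial coefficients are the only place where new classes can occur. Yang~\cite{yang} has announced that $\Mod_g$ has property (T) for $g\geqslant 5$ (see also~\cite{cfs}). We do not use this claim, which concerns unitary coefficients. If it is confirmed, then Theorem~\ref{thm: B} gives $\vb_1(\I_g)=\binom{2g}{3}-2g$ in those genera.

The proof has two parts. We first show that the homology of a finite regular cover of a surface has no unexpected quotient on which mapping classes act algebraically. The reason is that Dehn twists about two crossing curves give two averaging operators on a finite fibre of the cover, and averaging a function strictly decreases its norm unless it leaves the function unchanged. We then apply this to the subgroups of $\I_g$ that push a handle around the surface. This determines an equivariant homomorphism on powers of bounding pair maps. Such powers need not generate a subgroup of finite index, but when the coefficients have no invariants they still determine the homomorphism.

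Several ingredients have precedents. Putman~\cite{putmannote} and Bridson~\cite{bridson} showed that powers of Dehn twists die in the rational abelianisations of finite index subgroups. Putman and Wieland~\cite{pw} related these abelianisations to the homology of finite covers. Chen and Salter~\cite{chensalter} analysed finite index subgroups of handle-pushing groups through lifts of simple curves, in their proof that the Birman sequence does not virtually split. When the genus is large compared with the deck group, Landesman, Litt and Sawin~\cite{lls} give much finer information on the homology of covers than our Proposition~\ref{covers}, but we need the genus to stay fixed while the cover varies. The induction on generators in Proposition~\ref{equivariance} follows a device from~\cite{putmanconn}.

\section{Notation and preliminaries}

Our reference for standard facts about mapping class groups is~\cite{fm}. Surfaces are oriented, and mapping classes fix each puncture.

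\begin{notation}
We use the following conventions.
\begin{itemize}
\item $S_{g,n}$ is the surface of genus $g$ with $n$ punctures, and $S_g=S_{g,0}$.
\item $H=H_1(S_g;\Q)$, with intersection form $\langle\cdot,\cdot\rangle$. The group $\Mod_{g,n}$ acts on $H$ by filling in the punctures.
\item An \emph{algebraic representation} is a finite dimensional rational representation of the $\Q$-group $\Sp(H)$. Every such representation is completely reducible.
\item $T_a$ is the Dehn twist about a simple closed curve $a$. Signs are chosen so that $T_a(x)=x+\langle x,[a]\rangle[a]$ for $x\in H$.
\item $\nu_a$ is the element $x\mapsto\langle x,[a]\rangle[a]$ of the Lie algebra of $\Sp(H)$. Thus $T_a^k$ acts on every algebraic representation as $\exp(k\nu_a)$.
\item For a compact subsurface $Y$, the subgroup generated by the twists about curves in $Y$ is denoted by $\Mod(Y)$.
\end{itemize}
\end{notation}

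\begin{rmk}\label{dense}
A vector in an algebraic representation which is fixed by a non-zero power of $T_a$ is killed by $\nu_a$, and so is fixed by $T_a$. Hence a vector fixed by a finite index subgroup of $\Mod(Y)$ is fixed by $\Mod(Y)$. Similarly, every finite index subgroup of $\Mod_{g,n}$ has Zariski dense image in $\Sp(H)$.
\end{rmk}

We shall use four known results.

\begin{thm}[Johnson~\cite{johnson1,johnson3}]\label{johnson}
For $g\geqslant 3$ the group $\I_g$ is finitely generated, and there is a $\Mod_g$-equivariant homomorphism $\tau\colon\I_g\to U$ inducing an isomorphism $H_1(\I_g;\Q)\cong U$. The representation $U$ is irreducible, of dimension $\binom{2g}{3}-2g$.
\end{thm}

\begin{thm}[Putman~\cite{putmanconn}]\label{connected}
Let $g\geqslant 3$, and let $a$ and $a'$ be homologous non-separating simple closed curves in $S_g$. Then there is a sequence $a=a_0,a_1,\dots,a_r=a'$ of simple closed curves in the same homology class in which consecutive curves are disjoint.
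\end{thm}

\begin{thm}\label{arithmetic}
Let $g\geqslant 3$ and let $\Delta\leqslant\Sp_{2g}(\Z)$ have finite index.
\begin{itemize}
\item[(i)] $H^1(\Delta;V)=0$ for every algebraic representation $V$ \cite{bms,raghunathan}.
\item[(ii)] Every finite dimensional representation of $\Delta$ over $\Q$ agrees with an algebraic representation on a subgroup of finite index \cite[\S16]{bms}.
\item[(iii)] The restriction map $H^2(\Sp_{2g}(\Z);\Q)\to H^2(\Delta;\Q)$ is an isomorphism of one-dimensional spaces \cite{borel,tshishiku}, and the generator pulls back to a non-zero class in $H^2(\Mod_g;\Q)$ \cite{meyer}.
\end{itemize}
\end{thm}

\begin{thm}[Hain~{\cite[\S5]{hain}}]\label{hain}
Let $g\geqslant 3$ and let $V$ be an irreducible algebraic representation. Then $H^1(\Mod_{g,n};V)$ has dimension $n$ if $V\cong H$, dimension $1$ if $V\cong U$, and is zero otherwise.
\end{thm}

We also record a simple way of recognising the standard representation.

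\begin{lem}\label{quadratic}
Let $g\geqslant 2$, and let $a$ and $b$ be disjoint curves with linearly independent classes in $H$. If $V$ is a non-trivial irreducible algebraic representation on which $\nu_a^2=\nu_a\nu_b=0$, then $V\cong H$.
\begin{proof}
In the usual coordinates for the root system $C_g$ we may take $\nu_a$ and $\nu_b$ to be root vectors for $-2e_1$ and $-2e_2$. Let $v$ be a highest weight vector, of weight $\lambda_1\geqslant\lambda_2\geqslant\dots\geqslant\lambda_g\geqslant 0$. The two corresponding copies of $\mathfrak{sl}_2$ commute, and so $\nu_a^{\lambda_1}\nu_b^{\lambda_2}v\neq 0$. The hypothesis forces $\lambda_1=1$ and $\lambda_2=0$.
\end{proof}
\end{lem}

\section{Algebraic quotients of the homology of a finite cover}

In this section $\Sigma=S_{h,m}$ with $h\geqslant 2$, the point $q\in\Sigma$ is a base point, and $\pi=\pi_1(\Sigma,q)$. Regarding $q$ as an extra puncture, we let $\Mod_{h,m+1}$ act on $\pi$ by automorphisms. We write $H_\Sigma=H_1(S_h;\Q)$, and we write $[\gamma]\in H_\Sigma$ for the class of $\gamma\in\pi$.

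\begin{prop}[Cover Lemma]\label{covers}
Let $K$ be a finite index normal subgroup of $\pi$, preserved by a finite index subgroup $G\leqslant\Mod_{h,m+1}$. Let $V$ be an algebraic representation of $\Sp(H_\Sigma)$, and let $f\colon K\to V$ be a $G$-equivariant homomorphism. Assume that $m=0$ or that $V$ has no non-zero invariant vectors. Then there is an $\Sp(H_\Sigma)$-equivariant linear map $\delta\colon H_\Sigma\to V$ such that
\[ f(\gamma)=\delta([\gamma]) \]
whenever $\gamma\in K$ is a power of a non-separating simple loop. If $V$ has no non-zero invariant vectors, then this holds for all $\gamma\in K$.
\begin{proof}
By complete reducibility we may take $V$ to be irreducible, and we may assume that $f\neq 0$.

\smallskip\noindent\textbf{Step 0: passing to a closed cover.}
Let $p\colon\widetilde\Sigma\to\Sigma$ be the regular cover with fundamental group $K$. Let $P$ be the rational first homology of the closed surface obtained by filling in the punctures of $\widetilde\Sigma$. The group $G$ permutes these punctures, so $f$ sends a loop around any of them to a vector fixed by a finite index subgroup of $G$. If there are punctures at all, this vector is zero by our assumption and Remark~\ref{dense}. Hence $f$ induces a $G$-equivariant linear map $P\to V$, which we also call $f$.

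\smallskip\noindent\textbf{Step 1: the action of a twist.}
Let $a$ be an oriented non-separating simple closed curve in $\Sigma$. The components $\tilde a_1,\dots,\tilde a_r$ of $p^{-1}(a)$ all cover $a$ with the same degree $d(a)$. Let $L_a\leqslant P$ be the span of their classes, and define
\[ N_a(x)=\frac1{d(a)}\sum_{j=1}^r\langle x,\tilde a_j\rangle\,\tilde a_j\qquad(x\in P). \]
Represent $a$ by a curve missing $q$. For all sufficiently divisible $k$ the element $T_a^k$ lies in $G$, and its lift fixing the base point is $\prod_jT_{\tilde a_j}^{k/d(a)}$. This lift acts on $P$ as $1+kN_a$. Thus $f(1+kN_a)=\exp(k\nu_a)f$ for infinitely many $k$, and comparing linear terms gives
\begin{equation}\label{intertwine}
fN_a=\nu_af.
\end{equation}
Since $\langle x,N_ax\rangle=d(a)^{-1}\sum_j\langle x,\tilde a_j\rangle^2$, the kernel of $N_a$ is $L_a^\perp$. The intersection form on $P$ is non-degenerate, so counting dimensions shows that the image of $N_a$ is all of $L_a$. Therefore
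\begin{equation}\label{image}
f(L_a)=\nu_af(P).
\end{equation}

If $V$ is trivial, then \eqref{image} gives $f(L_a)=0$, and the proposition holds with $\delta=0$. Otherwise $f$ is onto, because $G$ is Zariski dense in $\Sp(H_\Sigma)$. We have $N_a^2=0$, and $N_aN_b=0$ whenever $a$ and $b$ are disjoint. By \eqref{intertwine} the same relations hold for $\nu_a$ and $\nu_b$ on $V$, and Lemma~\ref{quadratic} lets us identify $V$ with $H_\Sigma$. Now \eqref{image} reads $f(L_a)=\Q[a]$.

\smallskip\noindent\textbf{Step 2: averaging over the fibre.}
Let $\Phi=p^{-1}(q)$. This is a finite set on which $\pi$ acts transitively on the right, by path lifting. Let $a$ be a non-separating simple loop based at $q$. For $x\in\Phi$ let $a_x\in P$ be the class of the component of $p^{-1}(a)$ through $x$. By Step~1 there is a function $m_a\colon\Phi\to\Q$ with
\[ f(a_x)=d(a)\,m_a(x)\,[a], \]
and $m_a$ is constant on the orbits of $\langle a\rangle$. Let $E_a$ be the operator on $\R^\Phi$ that averages a function over these orbits. It is an orthogonal projection for the standard inner product.

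Let $b$ be a simple loop which crosses $a$ transversally at $q$ and meets it nowhere else, and put $\varepsilon=\langle[b],[a]\rangle=\pm1$. The lift of $b$ through $x$ meets $p^{-1}(a)$ exactly in the $d(b)$ points of the orbit $x\langle b\rangle$, and each of these crossings has sign $\varepsilon$. Hence
\[ N_a(b_x)=\frac{\varepsilon}{d(a)}\sum_{y\in x\langle b\rangle}a_y. \]
Applying $f$ and using \eqref{intertwine}, we get
\[ \varepsilon\sum_{y\in x\langle b\rangle}m_a(y)\,[a]=\nu_a\big(d(b)\,m_b(x)\,[b]\big)=\varepsilon\,d(b)\,m_b(x)\,[a]. \]
This says that $m_b=E_bm_a$. By symmetry $m_a=E_am_b$. It follows that $\|m_b\|\leqslant\|m_a\|\leqslant\|m_b\|$. An orthogonal projection preserves the norm only of the vectors that it fixes, and so
\begin{equation}\label{equal}
m_a=m_b.
\end{equation}

\smallskip\noindent\textbf{Step 3: $m_a$ is a constant independent of $a$.}
By \eqref{equal}, the function $m_a$ is invariant under $a$ and under every simple loop that crosses $a$ exactly once, at $q$. These loops generate $\pi$. Indeed, fix one such loop $b$. Then $\pi$ is generated by $a$, by $b$, and by simple loops $c$ that meet $a\cup b$ only at $q$ and that leave and return in the corner between the outgoing end of $b$ and one end of $a$. For each such $c$, one of $cb$ and $c^{-1}b$ is homotopic to a simple loop crossing $a$ exactly once, at $q$.

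Hence $m_a$ is a constant $\delta_a$. Equivalently, $f=\delta_ap_*$ on $L_a$, where $p_*\colon P\to H_\Sigma$ is the natural map. In particular $\delta_a$ depends only on the unbased curve. By \eqref{equal} we have $\delta_a=\delta_b$ when $a$ and $b$ meet exactly once. Any two non-separating curves are joined by a sequence of curves in which consecutive ones meet exactly once \cite[Chapter~4]{fm}. So all the $\delta_a$ are equal to a single scalar $\delta$.

Finally, $p_*$ also satisfies \eqref{intertwine}, and therefore
\[ \nu_a(f-\delta p_*)=(f-\delta p_*)N_a=0 \]
for every non-separating $a$. The image of $f-\delta p_*$ thus consists of invariant vectors of $H_\Sigma$, and is zero.
\end{proof}
\end{prop}

\section{Bounding pairs and equivariant homomorphisms}

We now turn to the closed surface $S=S_g$ with $g\geqslant 3$. Until Theorem~\ref{homs} we fix the following data:
\begin{itemize}
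\item a finite index normal subgroup $\Gamma$ of $\Mod_g$;
\item a finite index subgroup $\Lambda$ of $\I_g$ which is normal in $\Mod_g$;
\item an algebraic representation $V$ with no non-zero invariant vectors;
\item a homomorphism $f\colon\Lambda\to V$ with $f(\phi\gamma\phi^{-1})=\phi f(\gamma)$ for all $\phi\in\Gamma$ and $\gamma\in\Lambda$.
\end{itemize}
We extend $f$ to a function on $\I_g$ by setting $f(\gamma)=f(\gamma^k)/k$, for any $k>0$ with $\gamma^k\in\Lambda$. The extension is well defined and $\Gamma$-equivariant, and it is additive on commuting elements. We do not know yet that it is a homomorphism.

\begin{dfn}
A \emph{genus one bounding pair} is a pair $(Y,a)$, where $Y\subset S$ is a two-holed torus whose boundary curves $a$ and $a'$ are non-separating in $S$, and $a$ is oriented so that $Y$ lies on its left. We put
\[ B(Y,a)=T_aT_{a'}^{-1}\in\I_g. \]
\end{dfn}

\begin{rmk}\label{fixed}
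The element $B(Y,a)$ commutes with $\Mod(Y)$. So $f(B(Y,a))$ is fixed by $\Gamma\cap\Mod(Y)$, and by Remark~\ref{dense} it is fixed by all of $\Mod(Y)$.
\end{rmk}

The next lemma is where we need $V$ to have no invariants.

\begin{lem}\label{detect}
If $f(B(Y,a))=0$ for every genus one bounding pair, then $f=0$.
\begin{proof}
Let $b$ and $b'$ be disjoint, non-isotopic, homologous non-separating curves. A subsurface which they cobound can be cut into two-holed tori along further curves in the same homology class. This writes $T_bT_{b'}^{-1}$ as a product of commuting elements of the form $B(Y,a)$, and hence $f(T_bT_{b'}^{-1})=0$.

Now take $\gamma\in\Lambda$ and a non-separating curve $a$. The curves $\gamma(a)$ and $a$ are homologous, so Theorem~\ref{connected} gives a sequence $\gamma(a)=a_0,\dots,a_r=a$. Choose $k>0$ such that $T_a^k\in\Gamma$ and such that all the elements
\[ T_{a_i}^kT_{a_{i+1}}^{-k}=(T_{a_i}T_{a_{i+1}}^{-1})^k \]
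lie in $\Lambda$. Then
\[ \gamma\cdot T_a^k\gamma^{-1}T_a^{-k}=T_{a_0}^kT_{a_r}^{-k}=\prod_{i=0}^{r-1}T_{a_i}^kT_{a_{i+1}}^{-k}. \]
The homomorphism $f$ kills the right hand side, and sends the left hand side to $f(\gamma)-T_a^kf(\gamma)$. So $f(\gamma)$ is fixed by a power of every non-separating twist. By Remark~\ref{dense} it is an invariant vector, and hence it is zero.
\end{proof}
\end{lem}

For a one-holed torus $T\subset S$ let $H_T\leqslant H$ be its rational homology. Then $H=H_T\oplus H_T^\perp$, and $\Sp(H_T)\times\Sp(H_T^\perp)$ is a subgroup of $\Sp(H)$.

\begin{lem}[Pushing Lemma]\label{pushing}
For each one-holed torus $T\subset S$ there is a unique linear map $\delta_T\colon H_T^\perp\to V$ such that
\[ f(B(Y,a))=\delta_T([a]) \]
for every genus one bounding pair $(Y,a)$ with $T\subset Y$. The map $\delta_T$ is equivariant under $\Sp(H_T)\times\Sp(H_T^\perp)$.
\begin{proof}
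Let $c=\partial T$, and let $X$ be the closure of $S\smallsetminus T$. Cap $X$ with a disc centred at $q$, obtaining a closed surface $\Sigma$ of genus $g-1\geqslant 2$ with $H_\Sigma=H_T^\perp$. The kernel $D$ of the map from $\Mod(X)$ to the mapping class group of $\Sigma$ is the fundamental group of the unit tangent bundle of $\Sigma$ \cite[\S4.2.5]{fm}. It is contained in $\I_g$, its centre is $\langle T_c\rangle$, and $D/\langle T_c\rangle$ is the point-pushing group $\pi=\pi_1(\Sigma,q)$.

The subgroup $\Lambda\cap D$ has finite index in $D$. It is therefore the fundamental group of a circle bundle with non-zero Euler number over a closed surface, and its centre has finite image in its abelianisation. Hence $f$ kills $\Lambda\cap\langle T_c\rangle$, and descends to the image $K$ of $\Lambda\cap D$ in $\pi$. The subgroup $K$ is normal and of finite index in $\pi$. The resulting homomorphism $K\to V$ is equivariant under the image of $\Gamma\cap\Mod(X)$ in $\Mod_{g-1,1}$, which has finite index.

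We apply Proposition~\ref{covers}, with $m=0$, to the restriction of $V$ to $\Sp(H_T^\perp)$. This restriction may have invariant vectors, which the proposition allows.

Each genus one bounding pair $(Y,a)$ with $T\subset Y$ arises as follows. There is a non-separating simple loop in $\Sigma$, based at $q$ and homologous to $a$, whose annular neighbourhood becomes $Y$ when the disc is replaced by $T$. The element $B(Y,a)$ lies in $D$, and maps to the push along this loop, up to a sign that depends only on conventions. Applying the proposition to a power of this push gives an $\Sp(H_T^\perp)$-equivariant map $\delta_T$ with the required property.

The classes $[a]$ that occur span $H_T^\perp$, so $\delta_T$ is unique. By Remark~\ref{fixed} its image is fixed by $\Mod(T)$, and hence by $\Sp(H_T)$.
\end{proof}
\end{lem}

So far the maps $\delta_T$ are only known to be compatible with the action of $\Gamma$. We now show that they are compatible with the whole mapping class group.

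\begin{prop}\label{equivariance}
For every one-holed torus $T\subset S$ and every $\phi\in\Mod_g$ we have
\begin{equation}\label{transport}
\delta_{\phi(T)}=\phi\,\delta_T\,\phi^{-1}.
\end{equation}
\begin{proof}
Call the pair $(\phi,T)$ \emph{good} if \eqref{transport} holds.

\smallskip\noindent\textbf{Step 1: $(\phi,T)$ is good if $\phi(T)=T$.}
In this case $\phi$ acts on $H$ by an element of $\Sp(H_T)\times\Sp(H_T^\perp)$, and the claim is the last part of Lemma~\ref{pushing}.

\smallskip\noindent\textbf{Step 2: $(\phi,T)$ is good if $T\subset Y$ and $\phi\in\Mod(Y)$ for some genus one bounding pair $(Y,a)$.}
Both $T$ and $\phi(T)$ lie in $Y$, and $\phi$ fixes $[a]$. By Lemma~\ref{pushing} and Remark~\ref{fixed},
\[ \delta_{\phi(T)}([a])=f(B(Y,a))=\phi f(B(Y,a))=\phi\,\delta_T\,\phi^{-1}([a]). \]
The two sides of \eqref{transport} are thus $\Sp(H_{\phi(T)}^\perp)$-equivariant maps on $H_{\phi(T)}^\perp$ which agree on the non-zero vector $[a]$. Their domain is irreducible, so they are equal.

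\smallskip\noindent\textbf{Step 3: every pair is good.}
The group $\Mod_g$ is generated by the twists about the Humphries curves \cite[\S4.4]{fm}. These consist of a chain $c_1,\dots,c_{2g}$ and a curve $c_0$ that meets only $c_4$. We choose them so that $T$ is a regular neighbourhood of $c_1\cup c_2$. Every generator other than $T_{c_3}$ then preserves $T$. The remaining generator lies in $\Mod(Y)$, where $Y\supset T$ is a regular neighbourhood of $c_1\cup c_2\cup c_3$. This $Y$ is a two-holed torus with non-separating boundary curves.

Let $s$ be one of these generators or its inverse, so that $(s,T)$ satisfies the hypothesis of Step~1 or Step~2. These hypotheses are preserved by homeomorphisms. Hence $(\psi s\psi^{-1},\psi(T))$ is good for every $\psi\in\Mod_g$. If $(\psi,T)$ is good, then
\[ \delta_{\psi s(T)}=(\psi s\psi^{-1})\,\delta_{\psi(T)}\,(\psi s\psi^{-1})^{-1}=(\psi s)\,\delta_T\,(\psi s)^{-1}, \]
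and so $(\psi s,T)$ is good. Induction on word length completes the proof.
\end{proof}
\end{prop}

Putting these facts together, we obtain the following.

\begin{thm}\label{homs}
Let $g\geqslant 3$. Let $\Lambda\leqslant\I_g$ be a finite index subgroup, normalised by a finite index subgroup $\Gamma\leqslant\Mod_g$, and let $V$ be an algebraic representation with no non-zero invariant vectors. Then every $\Gamma$-equivariant homomorphism $f\colon\Lambda\to V$ has the form $\ell\circ\tau|_\Lambda$ for some $\Sp(H)$-equivariant linear map $\ell\colon U\to V$.
\begin{proof}
Two homomorphisms to $V$ which agree on a finite index subgroup are equal. Both $\Gamma$ and $\Lambda$ have finitely many conjugates in $\Mod_g$, so we may replace them by their normal cores. We are then in the situation considered above.

Fix $\phi\in\Mod_g$ and put
\[ f'(\gamma)=\phi^{-1}f(\phi\gamma\phi^{-1})\qquad(\gamma\in\Lambda). \]
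Since $\Gamma$ is normal, $f'$ is again a $\Gamma$-equivariant homomorphism, and its extension to $\I_g$ is given by the same formula. Let $(Y,a)$ be a genus one bounding pair, and choose a one-holed torus $T\subset Y$. By Lemma~\ref{pushing} and Proposition~\ref{equivariance},
\[ f'(B(Y,a))=\phi^{-1}\delta_{\phi(T)}(\phi[a])=\delta_T([a])=f(B(Y,a)). \]
Lemma~\ref{detect}, applied to $f'-f$, shows that $f'=f$.

Thus $f$ is $\Mod_g$-equivariant. In particular it is invariant under conjugation by $\I_g$. By the transfer, it extends uniquely to a homomorphism $\I_g\to V$, and uniqueness makes the extension $\Mod_g$-equivariant. Theorem~\ref{johnson} now gives $\ell$.
\end{proof}
\end{thm}

\begin{rmk}
The assumption $g\geqslant 3$ cannot be relaxed. Mess~\cite{mess} showed that $H_1(\I_2;\Z)$ is the permutation module on the set of orthogonal splittings of $H_1(S_2;\Z)$ into two unimodular planes. The representation $V=(\bigwedge^2H)/\Q$ contains a non-zero vector fixed by the subgroup that preserves both planes of a given splitting. Congruence subgroups $\Gamma$ of large level have many orbits of splittings, and so the dimension of $\Hom_\Gamma(\I_2,V)$ is unbounded.
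\end{rmk}

\section{Cohomology and the main results}

We are now in a position to compute the cohomology.

\begin{thm}\label{thm: A}
Let $g\geqslant 3$ and $n\geqslant 0$, let $\Gamma\leqslant\Mod_{g,n}$ have finite index, and let $V$ be a non-trivial irreducible algebraic representation of $\Sp(H)$. Then restriction $H^1(\Mod_{g,n};V)\to H^1(\Gamma;V)$ is an isomorphism. Its target has dimension $n$ if $V\cong H$, dimension $1$ if $V\cong U$, and is zero otherwise.
\begin{proof}
Restriction to a finite index subgroup is injective on cohomology with coefficients in a $\Q$-vector space. In view of Theorem~\ref{hain}, it is therefore enough to prove that
\[ \dim H^1(\Gamma;V)\leqslant n\dim\Hom_{\Sp(H)}(H,V)+\dim\Hom_{\Sp(H)}(U,V), \]
and in doing so we may assume that $\Gamma$ is normal. We argue by induction on $n$.

Let $n=0$. Put $\Lambda=\Gamma\cap\I_g$, and let $\Delta$ be the image of $\Gamma$ in $\Sp_{2g}(\Z)$. The inflation--restriction sequence is
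\[ 0\to H^1(\Delta;V)\to H^1(\Gamma;V)\to\Hom_\Gamma(\Lambda,V). \]
The first group vanishes by Theorem~\ref{arithmetic}(i). By Theorem~\ref{homs}, the last has dimension at most $\dim\Hom_{\Sp(H)}(U,V)$.

Now let $n\geqslant 1$, and consider the Birman sequence
\[ 1\to\pi_1(S_{g,n-1})\to\Mod_{g,n}\to\Mod_{g,n-1}\to 1. \]
Let $K=\Gamma\cap\pi_1(S_{g,n-1})$, and let $\Gamma'$ be the image of $\Gamma$ in $\Mod_{g,n-1}$. We have an exact sequence
\[ 0\to H^1(\Gamma';V)\to H^1(\Gamma;V)\to\Hom_\Gamma(K,V). \]
By the last sentence of Proposition~\ref{covers}, the last group has dimension at most $\dim\Hom_{\Sp(H)}(H,V)$. The inductive hypothesis for $\Gamma'$ finishes the proof.
\end{proof}
\end{thm}

For a torsion-free finite index subgroup $\Gamma\leqslant\Mod_{g,n}$, let $M_\Gamma$ be the quotient of Teichm\"uller space by $\Gamma$. This is a smooth complex quasi-projective variety, and it carries a family of curves with $n$ marked sections. The \emph{generic curve} is the fibre of this family over the function field of $M_\Gamma$.

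\begin{cor}\label{cor: C}
Let $g\geqslant 3$, let $\Gamma\leqslant\Mod_{g,n}$ be torsion-free of finite index, and let $C$ be the generic curve over the corresponding cover of $\mathcal M_{g,n}$. Then the canonical class and the $n$ marked points form a basis of $\Pic(C)\otimes\Q$.
\begin{proof}
Let $\omega$ be the canonical class and let $p_1,\dots,p_n$ be the marked points. Since $\omega$ has non-zero degree, we need only show that the classes $s_i=\omega-(2g-2)p_i$ form a basis of the degree zero part.

A line bundle of degree zero on $C$ is determined by the rational section of the relative Jacobian $J\to M_\Gamma$ that it defines. This section extends over $M_\Gamma$, because $J$ is an abelian scheme over a smooth variety. The exponential sequence assigns to it a class in $H^1(\Gamma;H_1(S_g;\Z))$. As $\Gamma$ fixes no non-zero vector of $H$, the theorem of the fixed part shows that a section is determined by its class; see \cite[\S7]{hain}. Hence the degree zero part of $\Pic(C)\otimes\Q$ embeds in $H^1(\Gamma;H)$, which has dimension $n$ by Theorem~\ref{thm: A}.

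Consider the elements of $\Gamma$ that push $p_j$ around the surface. On this subgroup the class of $s_i$ vanishes if $i\neq j$. If $i=j$, it is a non-zero multiple of the map sending a loop to its class in $H$. So the $s_i$ are linearly independent, and they form a basis.
\end{proof}
\end{cor}

In particular, the Jacobian of the unmarked generic curve has only torsion points over the function field of any finite \'etale cover of $\mathcal M_g$.

Theorem~\ref{thm: A} also lets us extend representations from $\Gamma$ to the whole group. Say that a finite dimensional representation over $\Q$ of a finite index subgroup of $\Mod_{g,n}$ is \emph{of symplectic type} if all its composition factors are restrictions of algebraic representations of $\Sp(H)$.

\begin{cor}
Let $g\geqslant 3$, and let $\Gamma\leqslant\Mod_{g,n}$ be a finite index subgroup with $H^1(\Gamma;\Q)=0$. Then every representation of $\Gamma$ of symplectic type extends uniquely to a representation of $\Mod_{g,n}$ of symplectic type.
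\begin{proof}
Put $G=\Mod_{g,n}$ and write the permutation module $\Q[G/\Gamma]$ as $\Q\oplus R$. For every $\Q G$-module $A$, Shapiro's lemma gives
\[ H^i(\Gamma;A)\cong H^i(G;A)\oplus H^i(G;A\otimes R). \]
Let $A$ be irreducible and algebraic. The second summand vanishes for $i=0$ by Zariski density. It vanishes for $i=1$ by Theorem~\ref{thm: A} when $A$ is non-trivial, and by hypothesis when $A$ is trivial. By induction on length, it vanishes for $i=0,1$ and every $A$ of symplectic type.

Taking $A=\Hom(W_2,W_1)$, we see that restriction to $\Gamma$ is an isomorphism on $\Hom$ and on $\Ext^1$ between any two $G$-modules of symplectic type. The statement about $\Ext^1$ gives existence of the extension, by induction on length. The statement about $\Hom$ gives uniqueness.
\end{proof}
\end{cor}

\subsection{The results in terms of virtual Betti numbers}

We finish by describing the whole rational abelianisation of a finite index subgroup of the Torelli group. In this subsection all homology has rational coefficients.

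\begin{thm}\label{thm: B}
Let $g\geqslant 3$ and let $\Lambda\leqslant\I_g$ be a finite index subgroup which is normal in $\Mod_g$. Then there is a finite index subgroup $\Gamma\leqslant\Mod_g$ containing $\Lambda$ such that $H_1(\Lambda;\Q)\cong U\oplus H_1(\Gamma;\Q)$ as $\Gamma$-modules. Moreover
\[ \vb_1(\I_g)=\vb_1(\Mod_g)+\binom{2g}{3}-2g. \]
\begin{proof}
\textbf{Step 1: the non-trivial part.}
By Theorem~\ref{johnson} the space $W=H_1(\Lambda)$ is finite dimensional. The group $\Mod_g$ acts on it by conjugation. By Selberg's lemma the image of $\Mod_g$ has a torsion-free subgroup of finite index; let $\Gamma$ be its preimage. The group $\Lambda$ acts trivially on $W$. Hence $\Lambda\leqslant\Gamma$, and $\Gamma\cap\I_g$ has finite, and therefore trivial, image.

So $\Gamma$ acts on $W$ through its image $\Delta\leqslant\Sp_{2g}(\Z)$. We shrink $\Delta$, and replace $\Gamma$ by the preimage of the smaller group. By Theorem~\ref{arithmetic}(ii) we may then assume that $W$ is an algebraic representation, while $\Gamma$ still contains $\Lambda$.

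Write $W=W_0\oplus W_1$, where $W_0$ is trivial and $W_1$ has no invariants. By Theorem~\ref{homs} the projection $\Lambda\to W_1$ factors through $\tau$, so $W_1$ is a quotient of $U$. On the other hand $\tau$ maps $W$ onto $U$. Thus $W_1\cong U$.

\smallskip\noindent\textbf{Step 2: the trivial part.}
The $\Gamma$-coinvariants of $W$ are $W_0$, so there is an exact sequence
\[ H_2(\Gamma)\to H_2(\Gamma/\Lambda)\to W_0\to H_1(\Gamma)\to H_1(\Gamma/\Lambda). \]
The group $\Gamma/\Lambda$ maps onto $\Delta$ with finite kernel, and so the two groups have the same rational homology. By Theorem~\ref{arithmetic}(i) the last term vanishes. By Theorem~\ref{arithmetic}(iii), and the injectivity of restriction from $\Mod_g$ to $\Gamma$, the first map is onto. Hence $W_0\cong H_1(\Gamma)$, which proves the first assertion.

\smallskip\noindent\textbf{Step 3: Betti numbers.}
Since $\I_g$ is finitely generated, each of its finite index subgroups contains a finite index subgroup which is normal in $\Mod_g$. The first Betti number does not decrease on passing to a subgroup of finite index. The first assertion therefore gives
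\[ \vb_1(\I_g)\leqslant\vb_1(\Mod_g)+\dim U. \]
Conversely, let $\Gamma_1$ be any finite index normal subgroup of $\Mod_g$, and take $\Lambda=\Gamma_1\cap\I_g$. The map $H_1(\Lambda)\to H_1(\Gamma_1)$ is onto by Theorem~\ref{arithmetic}(i). It kills the summand $U$, which has no coinvariants under any finite index subgroup of $\Mod_g$. So $\dim H_1(\Lambda)\geqslant\dim H_1(\Gamma_1)+\dim U$, and the reverse inequality follows.
\end{proof}
\end{thm}

Thus, in each genus $g\geqslant 3$, the following two statements are equivalent: no finite index subgroup of $\Mod_g$ maps onto $\Z$; and the Johnson homomorphism computes the rational abelianisation of every finite index subgroup of $\I_g$.

\begin{thebibliography}{99}

\bibitem{ac} E.~Arbarello and M.~Cornalba, The Picard groups of the moduli spaces of curves, \emph{Topology} 26 (1987), 153--171.

\bibitem{bms} H.~Bass, J.~Milnor and J.-P.~Serre, Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\geqslant3)$ and $\mathrm{Sp}_{2n}$ $(n\geqslant2)$, \emph{Publ. Math. IH\'ES} 33 (1967), 59--137.

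\bibitem{borel} A.~Borel, Stable real cohomology of arithmetic groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 235--272.

\bibitem{bridson} M.~R.~Bridson, Semisimple actions of mapping class groups on CAT(0) spaces, in \emph{Geometry of Riemann surfaces}, LMS Lecture Note Ser. 368 (2010), 1--14.

\bibitem{chensalter} L.~Chen and N.~Salter, The Birman exact sequence does not virtually split, \emph{Math. Res. Lett.} 28 (2021).

\bibitem{cfs} I.~Chifan, Z.~Flood and Y.~Suzuki, $W^*$-superrigidity of mapping class groups of closed surfaces and central quotients of braid groups, arXiv:2612.44444.

\bibitem{ershovhe} M.~Ershov and S.~He, On finiteness properties of the Johnson filtrations, \emph{Duke Math. J.} 167 (2018), 1713--1759.

\bibitem{fm} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{hain} R.~Hain, Torelli groups and geometry of moduli spaces of curves, in \emph{Current topics in complex algebraic geometry}, MSRI Publ. 28 (1995), 97--143.

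\bibitem{ivanov} N.~V.~Ivanov, Fifteen problems about the mapping class groups, in \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74 (2006), 71--80.

\bibitem{johnson1} D.~Johnson, The structure of the Torelli group I: a finite set of generators for $\mathcal I$, \emph{Ann. of Math.} 118 (1983), 423--442.

\bibitem{johnson3} D.~Johnson, The structure of the Torelli group III: the abelianization of $\mathcal I$, \emph{Topology} 24 (1985), 127--144.

\bibitem{lls} A.~Landesman, D.~Litt and W.~Sawin, Big monodromy for higher Prym representations, \emph{Geom. Topol.} 29 (2025).

\bibitem{mess} G.~Mess, The Torelli groups for genus 2 and 3 surfaces, \emph{Topology} 31 (1992), 775--790.

\bibitem{meyer} W.~Meyer, Die Signatur von Fl\"achenb\"undeln, \emph{Math. Ann.} 201 (1973), 239--264.

\bibitem{putmanconn} A.~Putman, A note on the connectivity of certain complexes associated to surfaces, \emph{Enseign. Math.} 54 (2008), 287--301.

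\bibitem{putmannote} A.~Putman, A note on the abelianizations of finite-index subgroups of the mapping class group, \emph{Proc. Amer. Math. Soc.} 138 (2010), 753--758.

\bibitem{putmanjohnson} A.~Putman, The Johnson homomorphism and its kernel, \emph{J. Reine Angew. Math.} 735 (2018), 109--141.

\bibitem{pw} A.~Putman and B.~Wieland, Abelian quotients of subgroups of the mapping class group and higher Prym representations, \emph{J. London Math. Soc.} 88 (2013), 79--96.

\bibitem{raghunathan} M.~S.~Raghunathan, Cohomology of arithmetic subgroups of algebraic groups I, \emph{Ann. of Math.} 86 (1967), 409--424.

\bibitem{tshishiku} B.~Tshishiku, Borel's stable range for the cohomology of arithmetic groups, \emph{J. Lie Theory} 29 (2019), 1093--1102.

\bibitem{yang} Yang, A complete classification of Kazhdan's property (T) and virtual first Betti numbers for mapping class groups, preprint (2026), Hexagon:2612.01223v1.

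\end{thebibliography}

\end{document}
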